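\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[Gieseker's conjecture on stratified bundles]
{An elementary proof of Gieseker's conjecture on stratified bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective variety in characteristic $p>0$, theorems of
Esnault--Mehta and Esnault--Sun read off from the \'etale fundamental
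group whether all stratified bundles are trivial, are iterated
extensions of rank $1$ objects, or are direct sums of rank $1$
objects. We prove the three statements by one argument, which uses
neither stability nor moduli spaces of bundles. The earlier proofs
also quote Hrushovski's theorem that a correspondence meets the graph
of Frobenius. We prove the form of it that is needed, using Hensel's
lemma and heights on curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and
let $\pi_1$ be the \'etale fundamental group of a smooth connected
projective $k$-variety $X$. In \cite{Gi}, Gieseker compares $\pi_1$
with the category of stratified bundles on $X$, and proposes three
equivalences:
\begin{itemize}
\item[(i)] all stratified bundles are trivial $\iff$ $\pi_1=\{1\}$;
\item[(ii)] all irreducible ones are of rank $1$ $\iff$
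$[\pi_1,\pi_1]$ is pro-$p$;
\item[(iii)] all are direct sums of rank $1$ objects $\iff$ $\pi_1$
is abelian and has no non-trivial quotient of $p$-power order.
\end{itemize}
He proves the implications from left to right. The opposite ones are
due to Esnault and Mehta \cite{EM} for (i), and to Esnault and Sun
\cite{ES} for (ii) and (iii). This note gives a simpler proof of all
three (see Theorem~\ref{main}).

The proof in \cite{EM} studies Frobenius pullback as a rational
self-map of the moduli space of stable bundles. For (iii), a second
moduli space, of extensions, is built in \cite{ES}, with its own
self-map. Sun \cite{Su} simplified the proof of (i) by constructing
Simpson's moduli space of framed semistable bundles in characteristic
$p$, and this space is used in the relative versions \cite{SZ},
\cite{La2}. As Langer notes in \cite{La2}, the proofs in this subject
depend on two deep results. One is the boundedness of semistable
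sheaves \cite{La1}. The other is Hrushovski's theorem
\cite[Corollary~1.2]{H}, whose shorter proof by Varshavsky \cite{Va}
still rests on alterations and on the Weil conjectures.

We quote neither result, and we construct no moduli space. A
stratified bundle is a sequence of bundles $E_n$ with
$E_n\cong F^*E_{n+1}$. We put the $E_n$ in an arbitrary family
$(\sE_t)_{t\in T}$ of finite type, and regard
$\sE_t\cong F^*\sE_{t'}$ as a constructible relation on $T$. The key
fact is that a constructible relation over $\bar\F_p$ with an infinite
path has a cycle (Theorem~\ref{cycle}). A cycle gives a Frobenius
periodic bundle, hence a representation of $\pi_1$. Since we may
impose any constructible condition on $t$, the cases (i), (ii), (iii)
are treated together, and extensions need no separate study.

Section~2 contains the facts on bundles. The boundedness argument
there follows Brenner--Kaid \cite{BK} and Yi \cite{Yi}. Section~3
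proves Theorem~\ref{cycle} and then the main theorem. The plan of
specializing to a periodic bundle over $\bar\F_p$ is that of
\cite{EM}, and Claim~\ref{repeat} adapts the argument on ``trains'' of
Ovchinnikov, Pogudin and Scanlon \cite{OPS}. The form of Hrushovski's
theorem that we need is Theorem~\ref{frob}. Its elementary proof is,
as far as we know, new. For polynomial self-maps of affine space, a
different elementary proof was given by Borisov and Sapir \cite{BS}.

Besides the foundations of algebraic geometry, including
Riemann--Roch and Quot schemes, we use five classical results, each
recalled where it is needed: Katz's description of stratified bundles,
Kleiman's boundedness criterion, the theorem of Lange and Stuhler,
Artin's fibration in curves, and the specialization of $\pi_1$.

\section{Stratified bundles}

We write $\F\subset k$ for the algebraic closure of $\F_p$, and $F$
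for the absolute Frobenius of any scheme. We may assume $\dim X\ge1$,
and we fix a very ample line bundle $\sO(1)$ on $X$.

\begin{defn}
A \emph{stratified bundle} on $X$ is an $\sO_X$-coherent module over
the sheaf $\sD_X$ of all differential operators.
\end{defn}

Such a module is locally free. Katz's theorem \cite[Theorem~1.3]{Gi}
identifies stratified bundles with sequences $E=(E_n)_{n\ge0}$ of
vector bundles equipped with isomorphisms $E_n\cong F^*E_{n+1}$. The
$\sD_X$-module is $E_0$, and an operator of order $<p^n$ acts on
$E_0=\sO_X\otimes_{F^n}E_n$ through the first factor.

We label the three conditions on a profinite group $G$ as follows.
\begin{itemize}
\item[$(G_1)$] $G$ is trivial.
\item[$(G_2)$] The closed commutator subgroup of $G$ is pro-$p$.
\item[$(G_3)$] $G$ is abelian and has no non-trivial quotient of
$p$-power order.
\end{itemize}
Each holds for $G$ if and only if it holds for all finite quotients of
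$G$. For completeness we include the easy direction
\cite[Theorem~1.10]{Gi}.

\begin{thm}[Gieseker]\label{easy}
In {\rm (i)}, {\rm (ii)} and {\rm (iii)}, the condition on stratified
bundles implies the condition on $\pi_1$.
\end{thm}

\begin{proof}
Let $Z\to X$ be a connected finite \'etale Galois cover with group
$G$. For a representation $M$ of $G$ over $k$, the equivariant
$\sD_Z$-module $\sO_Z\otimes M$ descends to a stratified bundle $E_M$
on $X$. The stratified bundle $\sO_Z$ is irreducible with endomorphism
ring $k$. Hence $M\mapsto E_M$ is fully faithful, and all subobjects
of $E_M$ come from subrepresentations. In the three cases, the regular
representation of $G$ is therefore trivial, triangularizable, or
diagonalizable. Accordingly $G$ is trivial, or $[G,G]$ is unipotent
and thus a $p$-group, or $G$ is abelian of order prime to $p$.
\end{proof}

For the converse we translate the problem into one on plain vector
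bundles. On a polarized smooth projective variety, call a line bundle
$L$ \emph{null} if
$$\chi(L^{i}(m))=\chi(\sO(m))\quad\text{for all } i,m\in\Z.$$
The left side is a polynomial in $(i,m)$ of degree at most the
dimension. So torsion line bundles are null, and being null is an open
and closed condition in families. If $L$ is null, so is $F^*L=L^p$. A
null line bundle has degree $0$, so it is trivial as soon as it has a
non-zero section. For a vector bundle $V\neq0$ we consider three
properties.
\begin{itemize}
\item[$(P_1)$] $V$ is trivial.
\item[$(P_2)$] $V$ has a null line bundle as a quotient.
\item[$(P_3)$] $V$ is a direct sum of null line bundles.
\end{itemize}

\begin{lem}\label{constr}
Let $X_T\to T$ be a polarized smooth projective family with
geometrically connected fibers over a noetherian scheme, and let
$\sE,\sE'$ be bundles of rank $r\ge1$ on $X_T$. The set of $t$ for
which the geometric fiber $\sE_t$ has $(P_j)$ is constructible. So is
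the set of $t$ for which the geometric fibers $\sE_t$ and $\sE'_t$ are
isomorphic.
\end{lem}

\begin{proof}
The null line bundle quotients of the fibers of $\sE$ form an open
subscheme $Q(\sE)$ of the Quot scheme with Hilbert polynomial
$\chi(\sO(m))$. It is of finite type over $T$, and its image is the
locus of $(P_2)$. The locus of $(P_3)$ is the image of the open subset
of the $r$-th fiber power of $Q(\sE)$ where
$\sE_t\to L_1\oplus\dots\oplus L_r$ is an isomorphism. For $(P_1)$,
add the closed conditions $H^0(L_i)\ne0$. Finally, the isomorphisms
$\sE_t\to\sE'_t$ form an open subscheme of the scheme of
homomorphisms, which is of finite type over $T$ \cite[7.7.8]{EGA}. In
each case Chevalley's theorem applies.
\end{proof}

\begin{lem}\label{back}
Let $E\neq0$ be a stratified bundle such that $E_n$ has $(P_j)$ for
infinitely many $n$. Then, as a stratified bundle, $E$ is trivial if
$j=1$, has a quotient of rank $1$ if $j=2$, and is a direct sum of
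rank $1$ objects if $j=3$.
\end{lem}

\begin{proof}
If $j=1$, all the $E_n$ are trivial. As $k$ is perfect, the maps
$F^*:H^0(E_{n+1})\to H^0(E_n)$ are then bijective. The successive
preimages of a basis of $H^0(E_0)$ trivialize $E$.

For $j=2,3$, put $Q=Q(E_0)$. Let $Q_n\subset Q(k)$ be the set of
quotients whose kernel is stable under the operators of order $<p^n$.
This set is closed. Indeed, let $\sL$ and $\sK$ be the universal
quotient and its kernel on $X\times Q$. For a local operator $D$ of
order $<p^n$ on $X$ and a local section $s$ of $\sK$, the image of
$Ds$ in $\sL$ is non-zero on an open set. The complement of $Q_n$ is
the image of the union of these sets under the open map
$X\times Q\to Q$.

Since $Q$ is noetherian, the decreasing sequence $Q_n$ is constant for
$n\ge n_0$, and then consists of $\sD_X$-module quotients. If
$E_n\to L$ is a null quotient, its pullback $E_0\to (F^n)^*L$ lies in
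$Q_n$. So it is a morphism of stratified bundles when $n\ge n_0$.
Apply this to the quotient given by $(P_2)$, or to each of the
projections given by $(P_3)$.
\end{proof}

\begin{lem}[Compare \cite{BK}, {\cite[Section~3]{Yi}}]\label{bounded}
Let $E$ be a stratified bundle of rank $r\geq 1$. There are an affine
$k$-scheme $T$ of finite type, a bundle $\sE$ of rank $r$ on
$X\times T$, and points $t_n\in T(k)$ with $\sE_{t_n}\cong E_n$ for
all $n$.
\end{lem}

\begin{proof}
Fix successive smooth hyperplane sections
$X=X_d\supset\dots\supset X_0$, with $\dim X_i=i$. By Kleiman's
criterion \cite[Theorem~1.7.8]{HL}, a set of bundles $V$ on $X$ is
bounded if it has finitely many Hilbert polynomials and the numbers
$h^0(V|_{X_i})$ are bounded. Here a set is called bounded if its
members occur among the fibers of one coherent sheaf on $X\times T$,
with $T$ of finite type.

As $X_i$ is reduced, Frobenius pullback is injective on sections, so
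$h^0(E_n|_{X_i})\le h^0(E_0|_{X_i})$. By the splitting principle,
${\rm ch}_i(E_n)=p^{-ni}{\rm ch}_i(E_0)$. Riemann--Roch then shows
that the integers $\chi(E_n(m))$, $0\le m\le d$, converge as
$n\to\infty$. So the Hilbert polynomial of $E_n$ is eventually
constant, and the criterion applies. By generic flatness, we may
replace $T$ by a finite disjoint union of locally closed affine
subschemes over which the sheaf is locally free of rank $r$.
\end{proof}

\begin{lem}\label{periodic}
Let $Z$ be a polarized smooth connected projective variety over $\F$
whose fundamental group satisfies $(G_j)$. If $V\ne0$ is a bundle on
$Z$ with $(F^\ell)^*V\cong V$ for some $\ell\ge1$, then $V$ has
$(P_j)$.
\end{lem}

\begin{proof}
By Lange and Stuhler \cite[Satz~1.4]{LS}, such a bundle becomes
trivial on a connected finite \'etale Galois cover. So it is
associated with a representation $M$ over $\F$ of the Galois group
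$G$. Characters of $G$ give torsion line bundles, which are null. The
case $j=1$ is clear. If $j=3$, then $G$ is abelian of order prime to
$p$, and $M$ is a sum of characters. If $j=2$, the $p$-group $[G,G]$
has non-zero invariants in $M^\vee$. The group $G$ acts on them
through an abelian quotient, so it has an eigenvector there. Thus $M$
has a quotient of dimension $1$.
\end{proof}

\section{Periodic points of correspondences}

The following theorem allows us to pass from the sequence $(E_n)$ to a
periodic bundle.

\begin{thm}\label{cycle}
Let $T$ be an affine scheme of finite type over $\F$, and let
$R\subset T\times T$ be constructible. Assume that there are
$t_0,t_1,\ldots\in T(k)$ with $(t_n,t_{n+1})\in R$ for all $n$. Then
there are $\ell\ge1$ and $u_0,\dots,u_\ell\in T(\F)$ with $u_\ell=u_0$
and $(u_i,u_{i+1})\in R$ for $0\le i<\ell$.
\end{thm}

We deduce it from the next statement. Varieties are irreducible and
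reduced. For a variety $Y$ over $\F$ with a model over $\F_q$, we
write $y\mapsto y^q$ for the $\F$-endomorphism that raises coordinates
to the $q$-th power. If $q=p^m$ with $m$ sufficiently divisible, two
given models yield the same map, and a given morphism of varieties
commutes with these maps.

\begin{thm}[Hrushovski]\label{frob}
Let $a,b:\Gamma\to Y$ be dominant morphisms of varieties over $\F$.
For all $q=p^m$ with $m$ sufficiently divisible, the equation
\begin{equation}\label{eq}
a(z)=b(z)^q
\end{equation}
has a solution $z\in\Gamma(\F)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{cycle}]
Let $R_\ell\subset T^{\ell+1}$ be the set of scheme-theoretic points
whose projections to all pairs of consecutive factors lie in $R$. It
is constructible, and non-empty by assumption. Call $\gamma\in R_\ell$
a \emph{chain} of length $\ell$, and call its projections
$\gamma_0,\dots,\gamma_\ell\in T$ its \emph{vertices}. The dimension
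of a vertex is that of its closure.

\begin{claim}\label{repeat}
Some chain has two equal vertices.
\end{claim}

\begin{proof}
Suppose not. We show, by descending induction on $d$, that the chains
with all vertices of dimension $\ge d$ have bounded length. For $d=0$
this is a contradiction. For $d>\dim T$ there are no such chains.

By the case $d+1$, there is an $\ell$ such that every chain of length
$\ell$ has a vertex of dimension $\le d$. Write $R_\ell$ as a finite
union of irreducible locally closed sets, and let $\Sigma$ be the
finite set of vertices of their generic points. Let $\gamma\in R_\ell$
have all vertices of dimension $\ge d$. It is a specialization of one
of these generic points $\gamma'$, and some $\gamma'_i$ has dimension
$\le d$. This forces $\gamma_i=\gamma'_i\in\Sigma$. So, in any chain
with all vertices of dimension $\geq d$, each block of $\ell+1$
consecutive vertices meets $\Sigma$. As the vertices are distinct, the
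length is less than $(\ell+1)(|\Sigma|+1)$.
\end{proof}

After truncation we have a chain $\gamma$ of length $\ell\ge1$ with
$\gamma_0=\gamma_\ell$. Let $Y$ be the closure of $\gamma_0$, and let
$\Gamma\subset R_\ell$ be a dense open subset of the closure of
$\gamma$. Apply Theorem~\ref{frob} to the last and first projections
$\Gamma\to Y$, with $q$ such that $T$, $R$ and $Y$ are defined over
$\F_q$. We obtain a chain $(u_0,\dots,u_\ell)$ of $\F$-points with
$u_\ell=u_0^q$. Its images under the iterates of $u\mapsto u^q$ are
chains, each starting where the previous one ends. Since
$u_0^{q^i}=u_0$ for some $i\geq1$, their concatenation returns to
$u_0$.
\end{proof}

We turn to Theorem~\ref{frob}. If \eqref{eq} has no solution, a
Hensel argument shows that $b(z)^q$ is never very close to $a(z)$, for
any absolute value. When these two points lie on the same curve of a
fixed family, this bounds the height of $b(z)^q$ by a multiple of the
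height of $z$ that does not depend on $q$, which is absurd.

Each affine variety below comes with a fixed closed embedding in an
affine space. Let $K\supset\F$ be a field with a non-archimedean
absolute value, necessarily trivial on $\F$. For $x\in K^N$ put
$|x|=\max_i|x_i|$ and $\|x\|=\max(1,|x|)$. A polynomial map $f$ over
$\F$ of degree $\le e$ satisfies
\begin{equation}\label{lip}
\|f(x)\|\le\|x\|^e,\qquad
|f(x')-f(x)|\le\|x\|^e\,|x'-x|\quad\text{if }|x'-x|\le1.
\end{equation}
The next lemma is a variant of Hensel's lemma for difference
equations, for which see \cite{H}, \cite{DH}.

\begin{lem}\label{hensel}
Let $a,b:\Gamma\to Y$ be morphisms of affine varieties over $\F$.
Assume that $a$ maps into a principal open set $Y_g=\{g\ne0\}$, and
makes $\sO(\Gamma)$ a free $\sO(Y_g)$-module of finite rank $\delta$.
There is a constant $C>0$ with the following property. If
$q\ge4\delta$, if the embedded variety $Y$ is defined over $\F_q$, and
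if \eqref{eq} has no solution in $\Gamma(\F)$, then
$$|a(z)-b(z)^q|\ge\|z\|^{-C}$$
for every $K$ as above and every $z\in\Gamma(K)$.
\end{lem}

\begin{proof}
We may take $K$ complete and algebraically closed. We first find a
constant $c>0$, depending only on $a$ and $g$, such that for
$z\in\Gamma(K)$ and $y\in Y(K)$ with $|y-a(z)|<\|z\|^{-c}$, there is
$z'\in\Gamma(K)$ with
\begin{equation}\label{lift}
a(z')=y,\qquad |z'-z|^\delta\le\|z\|^c\,|y-a(z)|.
\end{equation}
As $1/(g\circ a)$ is regular on $\Gamma$, the number $|g(a(z))|^{-1}$
is bounded by a fixed power of $\|z\|$. For $c$ large, \eqref{lip}
therefore gives $|g(y)|=|g(a(z))|$. So $y\in Y_g(K)$, and $\|y\|$ and
$|g(y)|^{-1}$ are bounded by a power of $\|z\|$ independent of $c$.
With indeterminates $\lambda_i$, consider
$$\Phi=\prod_{a(z')=y}\ \sum_i\lambda_i(z_i-z'_i),$$
where the $\delta$ points $z'$ are counted with multiplicity. This is
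a norm from $\sO(\Gamma)$ to $\sO(Y_g)$, so its coefficients are
regular functions of $(y,z)\in Y_g\times\Gamma$. They vanish on the
graph of $a$, so they lie in the ideal generated by the coordinates of
$y-a(z)$. For $c$ large, their absolute values are thus at most
$\|z\|^c|y-a(z)|$. By Gauss's lemma, the largest of these absolute
values is $\prod_{z'}|z-z'|$. Hence the point $z'$ nearest to $z$
satisfies \eqref{lift}.

Let $b$ be given by polynomials of degree $\le e$. Put
$C=2(c+e\delta)$ and $\epsilon(z)=|a(z)-b(z)^q|$. Suppose that
$\epsilon=\epsilon(z)<\|z\|^{-C}$, so that
$\|z\|^{c+e\delta}\epsilon\le\epsilon^{1/2}<1$. Apply \eqref{lift} to
$y=b(z)^q$. Then $|z'-z|^\delta\le\epsilon^{1/2}$, hence
$\|z'\|=\|z\|$, and by \eqref{lip}
$$\epsilon(z')=|b(z)-b(z')|^q
\le\big(\|z\|^{c+e\delta}\epsilon\big)^{q/\delta}
\le\epsilon^{q/(2\delta)}\le\epsilon^2.$$
We can therefore repeat the step from $z'$. The resulting sequence is
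Cauchy, and its limit in $\Gamma(K)$ solves \eqref{eq}. By the
Nullstellensatz there is a solution in $\Gamma(\F)$, contrary to the
assumption.
\end{proof}

We also need the first properties of Weil heights. Let $K$ be the
function field of a smooth projective curve over $\F$. Each closed
point $v$ gives an absolute value $|u|_v=\exp(-{\rm ord}_v u)$. The
height of $x\in K^N$ is
$$h(x)=\sum_v\log\|x\|_v.$$
One has $h(x^q)=q\,h(x)$, and $h(x)>0$ unless $x\in\F^N$. We write
$\ll$ for an inequality up to a positive constant factor which is
\emph{independent of $K$, of the point, and of $q$}. If $U$ is open in
an affine variety and $f:U\to\A^M$ is a morphism, then
\begin{equation}\label{height}
h(f(x))\ll h(x)\qquad\text{for } x\in U(K).
\end{equation}
Indeed, for polynomials this follows from \eqref{lip}. In general, $U$
is covered by finitely many open sets on which the coordinates of $f$
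are quotients of polynomials, and $h(u/u')\le h(u)+h(u')$ by the
product formula.

\begin{proof}[Proof of Theorem~\ref{frob}]
We use induction on $n=\dim Y$, the case $n=0$ being trivial. We are
free to replace $\Gamma$ by a locally closed subvariety on which $a$
and $b$ are still dominant. Hence we may also replace $Y$ by a
birational variety, and take $\Gamma$ affine.

\smallskip\noindent
\emph{Step 1: reductions.} By \cite[XI, 3.3]{SGA4}, $Y$ is birational
to the total space of a smooth projective family $\bar Y\to B$ of
geometrically irreducible curves, with $B$ a smooth affine variety of
dimension $n-1$. Embed $\bar Y$ in $B\times\PP^N$. We may assume that
$Y=\bar Y\cap(B\times\A^N)$. Let $\rho:Y\to B$ be the projection.

We may assume $\dim\Gamma=n$. For if $\dim\Gamma=n+e$, choose a point
through which the fibers of $a$ and $b$ have dimension $e$. A general
linear space of codimension $e$ through this point meets both fibers
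in finite sets. Take a component, through the point, of its
intersection with $\Gamma$. It has dimension $\geq n$, and $a$ and $b$
are generically finite on it. So it has dimension $n$, and both maps
are dominant.

Shrink $\Gamma$ so that $b$ makes it finite over an affine open subset
$Y'\subset Y$. The coordinates of $z\in\Gamma$ then satisfy monic
equations over $\sO(Y')$. If $f:Y'\to\A^M$ lists their coefficients,
then $\|z\|_v\le\|f(b(z))\|_v$ for all $v$. So \eqref{height} gives
\begin{equation}\label{lower}
h(z)\ll h(b(z))\qquad\text{for } z\in\Gamma(K).
\end{equation}
Finally, replace $\Gamma$ by $a^{-1}(Y_g)$ for a suitable $g\ne0$, so
that the hypothesis on $a$ in Lemma~\ref{hensel} holds. By
\eqref{height}, the bound \eqref{lower} remains true in the new
coordinates.

\smallskip\noindent
\emph{Step 2: an auxiliary affine variety.} Pull back $\bar Y\to B$
along $\rho a$. This gives a family of curves
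$\Gamma\times_B\bar Y\subset\Gamma\times\PP^N$ over $\Gamma$, with a
section $z\mapsto(z,a(z))$. The section is a Cartier divisor which is
ample on each fiber, as the fibers are irreducible curves. Since
$\Gamma$ is affine, this divisor is ample, and its complement $W$ is
an affine variety. Fix a closed embedding of $W$ in an affine space.

There is a constant $c'$ such that, over any valued field, every point
$w=(z,y)$ of $W$ with $y\in Y$ satisfies
\begin{equation}\label{pole}
\|w\|\le\Big(\|z\|\cdot\max\big(1,|y-a(z)|^{-1}\big)\Big)^{c'}.
\end{equation}
To see this, use $u=y-a(z)$ as the coordinate on $\A^N$; the
$B$-coordinates of $y$ and $a(z)$ agree. After this translation, $W$
is closed in $\Gamma\times(\PP^N\setminus\{0\})$. Now
$\PP^N\setminus\{0\}$ is covered by $N$ affine spaces, the $i$-th of
which has coordinates $1/u_i$ and $u_j/u_i$, $j\neq i$. On the $i$-th
chart, each coordinate function of $W$ is a polynomial in these and in
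$z$. Choosing $i$ with $|u_i|=|u|$ gives \eqref{pole}.

\smallskip\noindent
\emph{Step 3: comparison of heights.} None of the choices above
involves $q$. Now take $q=p^m\ge 4\delta$ with $m$ sufficiently
divisible, and suppose that \eqref{eq} has no solution. By induction,
applied to $\rho a,\rho b:\Gamma\to B$, the closed set
$$\{z\in\Gamma\mid \rho(a(z))=\rho(b(z))^q\}$$
is non-empty. It is a preimage of the diagonal of the smooth variety
$B$, so it is locally defined by $n-1$ equations. Thus it contains an
irreducible curve. Let $K$ be the function field of this curve and
$z\in\Gamma(K)$ its generic point, so that $h(z)>0$.

Put $y=b(z)^q\in Y(K)$. Then $\rho(y)=\rho(a(z))$, and
Lemma~\ref{hensel} gives $|y-a(z)|_v\ge\|z\|_v^{-C}$ for every $v$. In
particular $y\ne a(z)$, so $w=(z,y)$ lies in $W(K)$. By \eqref{pole}
we have $\|w\|_v\le\|z\|_v^{c'(1+C)}$ for every $v$, whence
$h(w)\ll h(z)$. Moreover $h(y)\ll h(w)$, by \eqref{height} applied to
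the map $(z,y)\mapsto y$ on the open subset of $W$ where $y\in Y$.
Together with \eqref{lower}, this yields
$$q\,h(z)\ll q\,h(b(z))=h(y)\ll h(w)\ll h(z).$$
So $q$ is bounded, which proves the theorem.
\end{proof}

\begin{thm}[Gieseker, Esnault--Mehta, Esnault--Sun]\label{main}
For a smooth connected projective variety $X$ over an algebraically
closed field $k$ of characteristic $p>0$, the following hold.
\begin{itemize}
\item[(i)] The group $\pi_1$ is trivial if and only if $X$ carries no
non-trivial stratified bundle.
\item[(ii)] The group $[\pi_1,\pi_1]$ is pro-$p$ if and only if $X$
carries no irreducible stratified bundle of rank $>1$.
\item[(iii)] The group $\pi_1$ is abelian and has no non-trivial
quotient of $p$-power order if and only if each stratified bundle on
$X$ is a direct sum of rank $1$ objects.
\end{itemize}
\end{thm}

\begin{proof}
One direction is Theorem~\ref{easy}. For the other, let $\pi_1$
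satisfy $(G_j)$, and let $E\ne0$ be a stratified bundle. By
Lemma~\ref{back}, it suffices to show that infinitely many $E_n$ have
$(P_j)$. Suppose not. After dropping finitely many terms, we may assume
that no $E_n$ has $(P_j)$.

Take $T$, $\sE$ and $t_n$ as in Lemma~\ref{bounded}. There is a
finitely generated $\F$-subalgebra $A\subset k$ such that $X$,
$\sO(1)$, $T$ and $\sE$ have models over $S=\Spec A$, where
$X_S\to S$ is smooth and projective with geometrically connected
fibers. From now on, $T$ and $\sE$ denote the models. So $T$ is affine
of finite type over $\F$, and all the points $t_n\in T(k)$ lie over
the same point $\Spec k\to S$. Consider the set
$$R=\{(t,t')\in T\times_ST\mid
\sE_t\cong F^*\sE_{t'}\text{ and $\sE_t$ does not have }(P_j)\},$$
where the conditions refer to geometric fibers. The absolute Frobenius
commutes with all morphisms, so $F^*\sE_{t'}$ is the fiber at $t'$ of
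the bundle $F^*\sE$. By Lemma~\ref{constr}, $R$ is constructible in
$T\times_ST$, hence in $T\times_\F T$. It contains $(t_n,t_{n+1})$ for
all $n$.

Theorem~\ref{cycle} gives a cycle $u_0,\dots,u_\ell=u_0$ in $T(\F)$.
Its points lie over a single $s\in S(\F)$. The bundle $V=\sE_{u_0}$ on
$X_s$ satisfies $V\cong(F^\ell)^*V$ and does not have $(P_j)$. On the
other hand, as $X_S\to S$ is smooth and proper, the specialization map
$\pi_1\to\pi_1(X_s)$ is surjective \cite[X, 1.8 and 2.4]{SGA1}. So
$\pi_1(X_s)$ satisfies $(G_j)$. This contradicts
Lemma~\ref{periodic}.
\end{proof}

We end with two comments on the method.

\begin{rmk}
Theorem~\ref{frob} asserts only that a solution exists. We do not
recover the count of solutions in \cite{H}, and we do not need it. For
a curve with $a=b={\rm id}$, our proof evaluates functions of two
variables at $(x,x^q)$ and counts poles. This idea goes back to the
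method of Stepanov and Bombieri \cite{Bo}.
\end{rmk}

\begin{rmk}
Over the complex numbers, the analogous results come from Malcev's
argument: a representation of a finitely generated group is defined
over a finitely generated ring, and can be reduced to a finite field
while keeping a given constructible property. Theorem~\ref{cycle}
takes the place of this reduction. The infinitely many points $t_n$
need not be defined over a common finitely generated ring, and we
never specialize them. They serve only to show that every $R_\ell$ is
non-empty.
\end{rmk}

\end{document}
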